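\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{intro-theorem}[intro]{Theorem}
\newtheorem{intro-corollary}[intro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\def\Q{{\mathbf Q}}
\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\P{{\mathbf P}}
\def\D{{\mathbf D}}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\fa{\mathfrak a}
\def\fp{\mathfrak p}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\depth}{depth}
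\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Cohomological dimension and Serre's conditions]{Cohomological dimension and Serre's conditions in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ideals of height $c$ whose quotient satisfies Serre's condition $(S_r)$, in an $n$-dimensional regular local ring essentially of finite type over a field of characteristic zero. We show that for every $r$ their cohomological dimension is at most $\frac{c-1}{c+r-1}\,n+o(n)$, and that the coefficient of $n$ is optimal whenever $r$ divides $c-1$. In these cases this gives the asymptotic answer to a question of Huneke.

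As an application, we obtain a Barth--Lefschetz theorem for projective schemes satisfying $(S_r)$, with no condition on the singular locus.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $I$ be a nonzero proper ideal in a regular local ring $R$ of dimension $n$ containing a field. Its cohomological dimension $\cd(R,I)$ is the largest $q$ with $H^q_I(R)\neq 0$. This number is a lower bound for the number of equations of $V(I)$, and it governs the Lefschetz theorems that $V(I)$ satisfies \cite{Ogus}. If the minimal primes of $I$ have height at most $c$, a theorem of Faltings \cite{Fal} gives $\cd(R,I)\leq \frac{c-1}{c}\,n+O(1)$. Huneke and Lyubeznik \cite{HL} lowered this to $\frac{c-1}{c+1}\,n+O(1)$ when $R/I$ is normal.

Huneke then asked for the largest possible value of $\cd(R,I)$ when $R/I$ satisfies Serre's conditions $(S_r)$ and $(R_s)$; see \cite{Hun} and \cite[\S2.2]{WZ}. Dao and Takagi obtained bounds under $(S_2)$ and $(S_3)$ \cite[Thm.~3.8]{DT}, and Dao and Vu treated squarefree monomial ideals satisfying $(S_2)$ \cite{DV}. The classical way to exploit a depth condition is the implication
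\begin{equation}\label{PS}
\depth R/I\geq r\ \Longrightarrow\ \cd(R,I)\leq n-r,
\end{equation}
which holds in positive characteristic by Peskine--Szpiro \cite{PS}. In characteristic zero it holds for $r\leq 3$, for rings essentially of finite type \cite{Var,DT}, and fails for every $r\geq 4$. See \cite{Bur} for a Hodge-theoretic account of this failure.

We show that the failure of \eqref{PS} costs only a term of lower order in $n$. Our main tool is the Hodge filtration on local cohomology \cite{Sai90,MP}. Throughout the introduction, $R$ is essentially of finite type over a field of characteristic zero, and we put $\epsilon(c)=2^{-c-1}$.

\medskip

\noindent{\bf The upper bound.} Our main result is the following.

\begin{intro-theorem}[$=$ Theorem \ref{main}]\label{A}
Assume $R/I$ is equidimensional of codimension $c$ and satisfies $(S_r)$ for some $r\geq 1$. Then
\[
\cd(R,I)\ \leq\ \frac{c-1}{c+r-1}\,n+8c\,n^{1-\epsilon(c)}.
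\]
\end{intro-theorem}

\begin{rmk} We make three comments on the statement.
\begin{enumerate}
\item[a)] Equidimensionality is automatic for $r\geq 2$. For $r=1$ and $r=2$ the coefficient of $n$ is that of Faltings and of Huneke--Lyubeznik. The substance of the theorem is the range $r\geq 4$.
\item[b)] The error term does not depend on $r$, and an error term with this property cannot be bounded. The maximal minors of a generic $a\times(a+c-1)$ matrix define a Cohen--Macaulay ring with $n=a(a+c-1)$ and $\cd(R,I)=a(c-1)+1$ \cite{BS}. We have not optimized $\epsilon(c)$.
\item[c)] Huneke posed his question for complete rings. We need the finite type hypothesis in order to use Hodge modules, and we impose no condition $(R_s)$.
\end{enumerate}
\end{rmk}

\noindent{\bf Sharpness.} Let $h(n,c,r)$ be the largest value of $\cd(R,I)$ over all pairs as in Theorem \ref{A}. A family of reduced examples gives the following.

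\begin{intro-corollary}[$=$ Corollary \ref{sharp}]\label{B}
For all $c,r\geq 1$ we have
\[
1-\frac{1}{\lceil c/r\rceil}\ \leq\ \liminf_{n\to\infty}\frac{h(n,c,r)}{n}\ \leq\ \limsup_{n\to\infty}\frac{h(n,c,r)}{n}\ \leq\ \frac{c-1}{c+r-1}.
\]
In particular, if $r$ divides $c-1$, then $h(n,c,r)/n$ converges to $\frac{c-1}{c+r-1}$.
\end{intro-corollary}

When $r$ does not divide $c-1$ the two bounds differ by a rounding, and we do not determine the limit.

\medskip

\noindent{\bf Projective schemes.} For singular subvarieties of codimension $c$ in $\P^N$, Lyubeznik \cite{LyuEt} proved Barth--Lefschetz theorems in degrees up to about $N/c$, and up to about $2N/(c+1)$ in the normal case. Under $(S_r)$ the range grows with $r$.

\begin{intro-corollary}[$=$ Corollary \ref{barth}]\label{Cc}
Let $Z\subseteq\P^N_{\C}$ be a closed subscheme of pure codimension $c\geq 2$ satisfying $(S_r)$. Then $H^i(\P^N,\Q)\to H^i(Z,\Q)$ is an isomorphism for
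\[
i<\frac{r}{c+r-1}\,N-9c\,N^{1-\epsilon(c)}.
\]
\end{intro-corollary}

We describe the proof of Theorem \ref{A}. A local cohomology class of high degree survives many multiplications by the complex that records local cohomology above degree $c$. If the class can be represented on a small thickening of $V(I)$, then $(S_r)$ controls almost all of these multiplications as well as \eqref{PS} would. To find such a class, we use that a function vanishing to order $\mu$ on the support of a Hodge module lowers its Hodge filtration by $\mu$. Equations of low order are removed by general projections.

\medskip

\noindent{\bf Outline.} Section \ref{prelim} collects what we need about Hodge modules, injective resolutions and projections. Section \ref{general} contains three general results on the Hodge filtration and on tensor products. In Section \ref{bounds} we combine them to prove Theorem \ref{A} and Corollaries \ref{B} and \ref{Cc}. Section \ref{open} lists some remaining problems.

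\section{Preliminaries}\label{prelim}

In this section and the next, schemes are of finite type over $\C$. We use the theory of $\cD$-modules as in \cite{HTT}, and mixed Hodge modules as in \cite{Sai88,Sai90}. Hodge filtrations are indexed as for right $\cD$-modules, and canonical bundles are trivialized whenever we work locally.

\subsection{Mixed Hodge modules and local cohomology}
For a scheme $Z$, let $\D_Z=\D(\Q_Z^H)$ be the dual of the constant Hodge module. It is the unit for the product $M\otimes^!M'=\D(\D M\otimes \D M')$ on $D^b\MHM(Z)$.

If $\pi\colon Z\to Y$ is finite and $Y$ is smooth, then $\pi_*$ is exact. We write $\rho_Y(M)$ for the complex of $\cD_Y$-modules underlying $\pi_*M[-\dim Y]$. When $\pi$ is a closed embedding, $\rho_Y$ carries $\otimes^!$ to $\otimes^L_{\cO_Y}$, and
\begin{equation}\label{lc}
\rho_Y(\D_Z)=R\Gamma_Z(\cO_Y).
\end{equation}
Thus $\cH^q_Z(\cO_Y)$ underlies $\cH^{q-\dim Y}\D_Z$.

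If $Z$ has pure dimension $d$, we put $\cT_Z=\tau^{>-d}\D_Z$. The morphism $\D_Z\to\cT_Z$ gives a natural transformation
\[
u\colon M\to M\otimes^!\cT_Z,
\]
whose $m$-th iterate we denote by $u^m$.

\subsection{Supports of the Hodge filtration}
For $M\in\MHM(Z)$ and an integer $l$, define the closed set
\[
S_l(M)=\bigcup_{p\leq l}\Supp\Gr^F_p\DR(M).
\]
Morphisms of mixed Hodge modules are strict, so on a smooth variety $F_l$ is an exact functor.

\begin{lem}\label{levels}
Let $\pi\colon Z\to Y$ be finite, with $Y$ smooth.
\begin{enumerate}
\item For $M\in\MHM(Z)$ we have $\Supp F_l(\pi_*M)=\pi(S_l(M))$.
\item We have $S_l(\cH^i\D_Z)=\emptyset$ for $l<0$. If $i$ is the largest integer with $x\in\Supp\cH^i\D_Z$, then $x\in S_{\dim Z}(\cH^i\D_Z)$.
\item Let $W\in D^b\MHM(Z)$, let $\iota\colon S\to Z$ be a closed subset containing every $S_l(\cH^iW)$, and put $W_S=\iota_*\iota^!W$. Then $F_p\cH^i\pi_*W_S\to F_p\cH^i\pi_*W$ is an isomorphism for all $i$ and all $p\leq l$.
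\end{enumerate}
\end{lem}

\begin{proof}
On a smooth variety, $\Gr^F_p\DR(M)$ is built from the $\Gr^F_{p'}M$ with $p'\leq p$ and lies in degrees $\leq 0$. It equals $F_pM$ wherever $F_{p-1}M=0$. Hence $S_l(M)=\Supp F_lM$ in this case. Since $\Gr^F\DR$ commutes with proper direct images \cite[\S2.3]{Sai88}, we get (1).

The complex $\Gr^F_p\DR(\D_Z)$ is dual to the shifted Du Bois complex $\underline\Omega^p_Z[-p]$, by \cite[\S2.4]{Sai88} and \cite[Thm.~0.2]{Sai00}. So it vanishes unless $0\leq p\leq\dim Z$. Embed $Z$ locally in a smooth variety. The equality $\cH^i\Gr^F_p\DR(\D_Z)=F_p\cH^i\D_Z$ holds if $F_{p-1}$ vanishes on all cohomology modules of $\D_Z$. It also holds if $i$ is the top degree and $F_{p-1}\cH^i\D_Z=0$. These two cases give (2).

The cone of $W_S\to W$ is $j_*j^*W$, where $j$ is the inclusion of $Z\setminus S$. By (1), for (3) it suffices to show that $F_l$ vanishes on its cohomology modules, in a local embedding. By d\'evissage and the \v Cech complex we reduce to $j_{g*}M$, where $j_g$ is the inclusion of a principal open set $\{g\neq0\}$ and $M$ is a module with $F_lM=0$. Then $F_l(j_{g*}M)$ is $g$-power torsion, and $j_{g*}M$ has no such torsion.
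\end{proof}

\subsection{Injective resolutions}
Let $R$ be the local ring of a smooth variety at a point that need not be closed. For an $R$-module $H$, let $\codim H$ be the least height of a prime in its support, with $\codim 0=\infty$. For a bounded complex $G$, put
\[
\delta(G)=\min_q\big(\codim H^q(G)-q\big).
\]
Thus $H^q(G)\neq0$ implies $\delta(G)\leq\dim R-q$. We call a bounded complex $J$ of injective modules \emph{$a$-thin} if $\codim J^k\geq k+a$ for all $k$.

\begin{lem}\label{tensor}
If $J$ is $a$-thin, then $\delta(G\otimes^LJ)\geq\delta(G)+a$.
\end{lem}

\begin{proof}
We may assume $G=H[-q]$ with $H$ finitely generated, and $J=E[-k]$. The module $\Tor_s(H,E)=\Hom(\Ext^s(H,R),E)$ has codimension at least $k+a$. It vanishes for $s<\codim H$, and otherwise it sits in degree $q+k-s\leq k-\delta(G)$.
\end{proof}

\begin{lem}\label{cousin}
Let $W$ be the localization to $R$ of a bounded complex of quasi-coherent $\cD$-modules, and let $J$ be its minimal injective resolution over $R$. Let $J^k_a\subseteq J^k$ consist of the elements whose support has codimension at least $k+a$. Then:
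\begin{enumerate}
\item $J_a$ is an $a$-thin subcomplex of $J$, and a direct summand in each degree.
\item Every morphism $G\to W$ in $D^b(R)$ with $\delta(G)\geq a$ factors through $J_a$.
\item If $\delta(W)\geq a$, then $J=J_a$.
\end{enumerate}
\end{lem}

\begin{proof}
For a prime $\fp$, the module $H^k_\fp(W_\fp)$ is a $\cD$-module supported at the closed point of $\Spec R_\fp$. It is therefore injective \cite[Thm.~2.4]{LyuD}. So $\Gamma_\fp(J_\fp)$ is a bounded minimal complex of injectives with injective cohomology, and its differential is zero.

The module $J^k_a$ is the sum of the summands $E(R/\fp)$ of $J^k$ with $\hgt\fp\geq k+a$. If $s\in J^k_a$ and $\hgt\fp\leq k+a$, then $s_\fp\in\Gamma_\fp(J_\fp)$, so $(ds)_\fp=0$. This proves (1).

If $\delta(G)\geq a$, then $\Hom(H^k(G),J^k/J^k_a)=0$ for all $k$. Since $J/J_a$ is a bounded complex of injectives, every morphism $G\to J/J_a$ vanishes, which gives (2).

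Finally, $E(R/\fp)$ occurs in $J^k$ only if $H^k_\fp(W_\fp)\neq0$. This forces $k\leq q+\dim H^q(W)_\fp\leq\hgt\fp-\delta(W)$ for some $q$, and (3) follows.
\end{proof}

\subsection{General projections}\label{projections}
Let $Z\subseteq\A^n$ be a closed subscheme of pure codimension $c\geq2$, with ideal $I$. Let $\cS$ be a finite set of irreducible closed subsets of $Z$. We choose successive general linear projections
\[
\A^n=Y_0\to Y_1\to\dots\to Y_{c-1},\qquad Y_t=\A^{n-t}.
\]
They are finite on $Z$. Write $Z_t$ and $V_t$ for the reduced images in $Y_t$ of $Z$ and of $V\in\cS$. Note that $Z_{c-1}$ is a hypersurface. For $1\leq t\leq c-1$, let $\nu_t(V)$ be the order of vanishing of the ideal of $Z_{t-1}$ at a general point of $V_{t-1}$. By semicontinuity,
\begin{equation}\label{mono}
V\subseteq V'\ \Longrightarrow\ \nu_t(V')\leq\nu_t(V).
\end{equation}

Since $Z_{t-1}$ has codimension at least $2$, a general line through any given point of it meets it only there, with length equal to the order of its ideal at that point. This is a constructible condition on the point and the direction. As the projections are general, we therefore have:
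\begin{itemize}
\item[$(*)$] For $V\in\cS$, the fiber of $Z_{t-1}\to Y_t$ over a general point of $V_t$ is a single point, of length $\nu_t(V)$.
\end{itemize}

\begin{lem}\label{proj}
Let $V\in\cS$ and $0\leq t\leq c-1$. Let $\pi\colon Z\to Y_t$ be the projection and $y$ the generic point of $V_t$. Put $R=\cO_{Y_t,y}$ and $A=\cO_{Z,V}$.
\begin{enumerate}
\item The generic point of $V$ is the only point over $y$. In particular $A=(\pi_*\cO_Z)_y$.
\item If $V\subseteq V'\in\cS$ and $\nu_s(V')=\nu_s(V)$ for all $s\leq t$, then $\pi$ is bijective over the intersection of $V'_t$ with a neighborhood of $y$.
\item There is a finitely generated $R$-module $B$ that surjects onto $\cO_{Z_t,y}$ and has a filtration of length at most $\nu_1(V)\cdots\nu_t(V)$ whose quotients are $A$-modules.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $(*)$. Put $R_s=\cO_{Y_s,V_s}$, and let $z_s$ be the coordinate on the fibers of $Y_{s-1}\to Y_s$. By $(*)$ and Nakayama's lemma, there is a monic $f_s\in R_s[z_s]$ of degree $\nu_s(V)$ that vanishes on $Z_{s-1}$ and defines its fiber over the generic point of $V_s$. The ring $R_s[z_s]/(f_s)$ is then local, so it equals $R_{s-1}/(f_s)$.

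In the situation of (2), property $(*)$ for $V'$ shows that $f_s$ has only one root over a general point of $V'_s$. The same then holds over every point of $V'_s$ where $f_s$ is defined. Applying this for $s=1,\dots,t$ gives (2).

For (3), the ring $C=R_0/(f_1,\dots,f_t)$ is free of rank $\nu_1(V)\cdots\nu_t(V)$ over $R=R_t$. Let $R'$ be the normalization of $R$ in a finite Galois extension of its fraction field $K$ that contains the residue fields of $C\otimes_RK$. Let $\sigma_1,\dots,\sigma_N\colon C\to R'$ be the $R$-algebra homomorphisms, so that $N$ is at most the rank of $C$. By flatness, the corresponding sections cover $\Spec(C\otimes_RR')$.

Put $\fa_i=\sigma_i(I)R'$. Since $\Spec A\subseteq\Spec C$ as sets, every point of $\Spec R'$ over $Z_t$ lies in some $V(\fa_i)$. So $\fa_1\cdots\fa_N$ lies in the radical ideal of the preimage of $Z_t$, which is Galois invariant. The trace $R'\to R$ therefore induces a surjection from $B=R'/\fa_1\cdots\fa_N$ onto $\cO_{Z_t,y}$. Filter $B$ by the ideals $\fa_1\cdots\fa_i$. The $i$-th quotient is a module over the $A$-algebra $R'/\fa_i$.
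\end{proof}

\section{General Results}\label{general}

\subsection{Order of vanishing and the Hodge filtration}
The case $\mu=1$ of the next statement is \cite[Lem.~3.2.6]{Sai88}, and we deduce the general case from it. For local cohomology modules, a related statement about symbolic powers was proved by Chen, Dirks and Olano \cite{CDO}.

\begin{prop}\label{order}
Let $M$ be a mixed Hodge module on a smooth variety $Y$, supported on a closed set $S$. If $f\in\cO_Y$ vanishes to order at least $\mu$ at every closed point of $S$, then $f\cdot F_pM\subseteq F_{p-\mu}M$ for all $p$.
\end{prop}

\begin{proof}
We may assume $Y$ is affine, and we argue by induction on $\dim S$. Choose a function $g$ such that $S\cap\{g\neq0\}$ is smooth and $\dim(S\cap\{g=0\})<\dim S$. On $\{g\neq0\}$ the function $f$ lies in the $\mu$-th power of the ideal of $S$, so the assertion holds there by the case $\mu=1$.

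Let $\widetilde M=\bigoplus_i M\partial_t^i$ be the direct image under the graph embedding of $g$. It suffices to prove the assertion for $\widetilde M$. Multiplication by $f$ commutes with $\partial_t$ and preserves the $V$-filtration along $t=0$. If $j$ denotes the inclusion of $\{t\neq0\}$, then by \cite[\S3.2]{Sai88} we have
\begin{equation}\label{V}
F_pV_{<0}\widetilde M=V_{<0}\widetilde M\cap j_*j^{-1}F_p\widetilde M,\qquad
F_p\widetilde M=\sum_{i\geq0}(F_{p-i}V_0\widetilde M)\,\partial_t^i .
\end{equation}

Let $v\in F_pV_0\widetilde M$. The filtered module $\Gr^V_0\widetilde M$ underlies a mixed Hodge module supported on $S\cap\{g=0\}$. By induction we can write $fv=v'+v''$ with $v'\in F_{p-\mu}V_0\widetilde M$ and $v''\in V_{<0}\widetilde M$. On $\{t\neq0\}$ the element $fv$ lies in $F_{p-\mu}$, hence so does $v''$. The first formula in \eqref{V} now gives $v''\in F_{p-\mu}\widetilde M$, so $fv\in F_{p-\mu}\widetilde M$. The second formula finishes the proof.
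\end{proof}

\subsection{Classes of high degree}
The next result is a form of the mechanism behind the bounds of \cite{Fal} and \cite{HL}.

\begin{prop}\label{inj}
Let $Z\subseteq X$ have pure codimension $c\geq 2$ in a smooth variety of dimension $n$. Let $m\geq1$, assume $j_0=j-m(c-1)\geq2$, and put $W=\tau^{\geq j_0-n}\D_Z$. Then $u^m$ is injective on $\cH^{j-n}W$.
\end{prop}

\begin{proof}
We apply $\rho_X$, and write $\Gamma$, $T$ and $W$ for the images of $\D_Z$, $\cT_Z$ and $W$. Put $P=\tau^{\leq c}\Gamma$. A complex $C$ supported on $Z$ satisfies $C\otimes^L\Gamma\cong C$, so there is a triangle
\[
C\otimes^LP\to C\xrightarrow{\,u\,}C\otimes^LT\xrightarrow{+1}.
\]
Hence tensoring with $T$ raises the top degree of $C$ by at most $c-1$.

The complex $W\otimes^LP$ is the cone of $(\tau^{<j_0}\Gamma)\otimes^LP\to P$, so it lies in degrees $\leq j_0+c-2$. For $0\leq i<m$ it follows that $W\otimes^LT^{\otimes i}\otimes^LP$ lies in degrees $<j_0+(i+1)(c-1)\leq j$. The triangle for $C=W\otimes^LT^{\otimes i}$ then shows that $u$ is injective on $\cH^j(C)$.
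\end{proof}

\subsection{Classes on a thickening}
The following proposition is the only place where $(S_r)$ is used.

\begin{prop}\label{serre}
Let $\pi\colon Z\to Y$ be finite, with $Z$ of pure dimension and $Y$ smooth. Let $S\subseteq Y$ be a closed set over which $\pi$ is bijective, and let $y\in S$ be a point, not necessarily closed. Put $R=\cO_{Y,y}$, and assume that $A=(\pi_*\cO_Z)_y$ satisfies $(S_r)$.

Let $M\in D^b\MHM(Z)$ be supported on $\pi^{-1}(S)$, and put $W=\rho_Y(M)_y$. Suppose we are given morphisms
\[
B[-j]\to G\to W
\]
in $D^b(R)$, where $B$ is a finitely generated module with a filtration of length $N$ whose quotients are $A$-modules. If the image of $B$ in $H^j(W)$ contains a class $\alpha$ with $u^m(\alpha)\neq0$, then
\[
\delta(G)+r(m-N+1)\leq\dim R-j.
\]
\end{prop}

\begin{proof}
Put $b=\dim Y-\dim Z$, $\Gamma=\rho_Y(\D_Z)_y$ and $T=\rho_Y(\cT_Z)_y=\tau^{>b}\Gamma$.

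\smallskip
\noindent\textbf{Step 1: Extending $u$ to complexes of $R$-modules.}
Let $\tr\colon\Gamma\to R$ be dual to $\Q_Y\to\pi_*\Q_Z$. The latter is an isomorphism over $S$, so $R\Gamma_S(\tr)$ is an isomorphism. For every complex $C$ of $R$-modules with cohomology supported on $S$, we obtain a natural morphism
\[
u\colon C\xleftarrow{\ \sim\ }C\otimes^L\Gamma\longrightarrow C\otimes^LT.
\]
This agrees with the earlier $u$. Indeed, for $M$ supported over $S$ and any $M'$, the natural morphism $\pi_*(M\otimes^!M')\to\pi_*M\otimes^!\pi_*M'$ is compatible with units. It is an isomorphism because its dual is one on stalks.

\smallskip
\noindent\textbf{Step 2: Complexes of $A$-modules.}
Let $A^\vee=R\Hom_R(A,R)$. We claim that the evaluation $A^\vee\to R$ at $1$ factors through $\tr$. Locally on $Y$, embed $Z$ in $P=\P^t\times Y$, with projection $p\colon P\to Y$. By Grothendieck duality, the morphisms
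\[
Rp_*R\cH om(\cO_Z,\omega_P)[t]\to Rp_*R\Gamma_Z(\omega_P)[t]\to p_+R\Gamma_Z(\omega_P)[t]
\]
give a morphism $A^\vee\to\Gamma$. The composite $Rp_*\omega_P[t]\to p_+\omega_P[t]\to\omega_Y$ is an isomorphism, so it is the Grothendieck trace up to a unit. This proves the claim.

Next, $\delta(\tau^{>b}A^\vee)\geq r$. To see this, suppose $\Ext^q_R(A,R)_\fp\neq0$ with $q>b$. Then at some prime over $\fp$ the ring $A$ has depth at most $\hgt\fp-q$, which is less than its dimension $\hgt\fp-b$. Condition $(S_r)$ gives $\hgt\fp-q\geq r$.

Replace $T$ by its minimal injective resolution, and let $T'=T_r$ be the subcomplex of Lemma \ref{cousin}. By \eqref{lc} and Grothendieck's vanishing theorem, $\dim\Supp\cH^i\D_Z\leq-i$, that is, $\delta(T)\geq0$. So $T'$ is $r$-thin and $T/T'$ is $0$-thin. The composite $A^\vee\to\Gamma\to T$ factors through $\tau^{>b}A^\vee$, and hence through $T'$ by Lemma \ref{cousin}(2).

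Now let $C$ be a complex of $A$-modules supported on $S$. The module structure gives a section of the evaluation $C\otimes^L_RA^\vee=R\Hom_R(A,C)\to C$. Therefore $u$ factors as $C\to C\otimes^LA^\vee\to C\otimes^LT$, and we conclude that
\begin{equation}\label{kill}
C\xrightarrow{\,u\,}C\otimes^LT\to C\otimes^L(T/T')\quad\text{is zero.}
\end{equation}

\smallskip
\noindent\textbf{Step 3: Filtered complexes.}
Say that a bounded complex $E$ of $R$-modules, with a filtration $0=E_{-1}\subseteq E_0\subseteq\dots\subseteq E_{N-1}=E$, has \emph{type $a$} if each $\Gr_sE$ is a complex of $A$-modules supported on $S$ and $\delta(\Gr_sE)\geq a-rs$.

Represent $T'\to T$ by a termwise split inclusion of bounded complexes of flat modules. Given $E$ of type $a$, define
\[
E'_s=E_s\otimes T'+E_{s-1}\otimes T\subseteq E\otimes T,\qquad E'=E'_{N-1}.
\]
Then $\Gr_sE'=(\Gr_sE\otimes T')\oplus(\Gr_{s-1}E\otimes T/T')$, so $E'$ has type $a+r$ by Lemma \ref{tensor}. Moreover $(E\otimes T)/E'=\Gr_{N-1}E\otimes T/T'$. By \eqref{kill} and the naturality of $u$, for every $\beta\in H^j(E)$ the class $u(\beta)$ lifts to $H^j(E')$.

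\smallskip
\noindent\textbf{Step 4: Conclusion.}
Put $a=\delta(G)$, and let $J$ be the minimal injective resolution of $W$. Its terms are supported on $S$. By Lemma \ref{cousin}, the morphism $B[-j]\to W$ factors through $J_a$, which gives a class $\beta\in H^j(E)$ for $E=\Hom_R(B,J_a)$. Evaluation at a suitable element of $B$ is a morphism $E\to W$ carrying $\beta$ to $\alpha$.

The filtration of $B$ induces one on $E$. Its quotients are complexes of $A$-modules whose $k$-th terms have codimension at least $k+a$, so $E$ has type $a$. Applying Step 3 $m$ times, we find that $u^m(\alpha)$ comes from $H^j(E^{(m)})$, where $E^{(m)}$ has type $a+rm$. This group is therefore nonzero, and
\[
a+rm-r(N-1)\leq\delta(E^{(m)})\leq\dim R-j. \qedhere
\]
\end{proof}

\section{Cohomological Dimension under Serre's Conditions}\label{bounds}

\subsection{The upper bound}
We recall the statement of Theorem \ref{A}.

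\begin{thm}[$=$ Theorem \ref{A}]\label{main}
Let $R$ be a regular local ring of dimension $n$, essentially of finite type over a field of characteristic zero. Assume $R/I$ is equidimensional of codimension $c\geq1$ and satisfies $(S_r)$ for some $r\geq 1$. Then
\[
\cd(R,I)\ \leq\ \frac{c-1}{c+r-1}\,n+8c\,n^{1-\epsilon(c)}.
\]
\end{thm}

\begin{proof}
If $c=1$ then $\cd(R,I)=1$, so assume $c\geq2$.

\smallskip
\noindent\textbf{Step 1: Reductions.}
Enlarging the ground field inside $R$, we may assume that $R$ is the local ring at a closed point of a smooth affine variety $X$ of dimension $n$. After shrinking $X$, the ideal $I$ defines a subscheme $Z$ of pure codimension $c$ satisfying $(S_r)$. These properties, and the nonvanishing of $\cH^q_Z(\cO_X)$, are unaffected by field extensions. Descending to a finitely generated field and embedding it in $\C$, we reduce to a closed point $x$ of a complex variety.

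Embed $Z$ in an affine space and project generally to $\A^n$. Since $\dim Z<n$ and $\dim T_xZ\leq n$, this map is finite and is a closed embedding over a neighborhood of the image of $x$. By \eqref{lc}, replacing $Z$ with its image does not change the cohomological dimension at $x$. So we may assume that $Z\subseteq\A^n$ is closed of pure codimension $c$ and satisfies $(S_r)$ near $x$.

\smallskip
\noindent\textbf{Step 2: An extremal class.}
Put $e=c-1$ and $k=\lfloor n^{\epsilon(c)}\rfloor$. We may assume $k\geq2$, since otherwise the asserted bound exceeds $n$. Set
\[
\mu_t=k^{2^t},\qquad m_t=k^{2^{t+1}-1},\qquad \sigma=\frac{e}{e+r(1-1/k)}.
\]
These numbers satisfy
\begin{equation}\label{numerics}
m_t=k\,\mu_1\cdots\mu_t,\qquad \mu_{t+1}=k\,m_t,\qquad (1-\sigma)e=\sigma r(1-1/k).
\end{equation}

Write $H^q=\cH^{q-n}\D_Z$. Let $\cS$ be the set of irreducible components through $x$ of the sets $S_l(H^q)$, for all $l$ and $q$. It is finite, because $S_l(H^q)$ is empty for $l<0$ and constant for $l\gg0$. Choose projections as in Subsection \ref{projections}.

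We say that a triple $(V,q,l)$ \emph{occurs} if $V\in\cS$ and $V\subseteq S_l(H^q)$. In that case $l\geq0$, and we put
\[
\Phi(V,q,l)=q-\sigma\codim V-\frac{c\,l}{k}-c\,m_e\sum_{s=1}^{e}\min\{\nu_s(V),\mu_s\},
\]
with the codimension taken in $\A^n$. Fix an occurring triple $(V,j,l)$ at which $\Phi$ is maximal.

\begin{claim}\label{claim}
We have $j\leq e\,m_e+1$.
\end{claim}

\smallskip
\noindent\textbf{Step 3: Proof of the claim.}
Suppose $j\geq e\,m_e+2$. Let $t\in\{0,\dots,e\}$ be the largest index such that $\nu_s(V)<\mu_s$ for all $1\leq s\leq t$. Put $m=m_t$ and $j_0=j-em\geq2$. Call a pair $(V',q)$ \emph{close} if $(V',q,l)$ occurs, $V\subseteq V'$ and $q\geq j_0$. The maximality of $\Phi$ has three consequences:
\begin{enumerate}
\item[(a)] For close pairs, $\min\{\nu_s(V'),\mu_s\}=\min\{\nu_s(V),\mu_s\}$ for all $s$.
\item[(b)] $V\not\subseteq S_{l-km}(H^q)$ for all $q\geq j_0$.
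\item[(c)] For close pairs, $\codim V'-q\geq\codim V-j-rm(1-1/k)$.
\end{enumerate}
Indeed, passing from $(V,j)$ to a close pair lowers $q-\sigma\codim V$ by at most $em$, and by \eqref{mono} it increases no $\nu_s$. A failure of (a) would gain at least $cm_e>em$ in the last term of $\Phi$. A failure of (b) would gain $cm>em$ in the third term. For (c), write $q-\sigma\codim V'=(1-\sigma)q-\sigma(\codim V'-q)$ and use the last equality in \eqref{numerics}.

Now put
\[
W=\tau^{\geq j_0-n}\D_Z,\qquad S=\bigcup_{q\geq j_0}S_l(H^q),
\]
and let $W_S$ be as in Lemma \ref{levels}(3). Let $\pi\colon Z\to Y=Y_t$ be the projection, $y$ the generic point of $V_t$, and $R_t=\cO_{Y,y}$. By Lemma \ref{proj}(1), near $y$ the set $\pi(S)$ is the union of the $V'_t$ over all close pairs. By (a) and the choice of $t$, these satisfy $\nu_s(V')=\nu_s(V)$ for $s\leq t$. So by Lemma \ref{proj}(2), the map $\pi$ is bijective over $\pi(S)$ near $y$.

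The object $\pi_*W_S[-\dim Y]$ is a direct image from $\pi(S)$. We may therefore represent it by a bounded complex $M^\bullet$ of mixed Hodge modules on $Y$ supported on $\pi(S)$. Let $G=(F_lM^\bullet)_y$. By Lemma \ref{levels}, for $p\leq l$ the sheaf $\cH^{q-t}(F_pM^\bullet)$ has support $\pi(S_p(H^q))$ if $q\geq j_0$, and vanishes otherwise. Hence $H^{j-t}(G)\neq0$, and (c) gives
\begin{equation}\label{deltaG}
\delta(G)\geq\codim V-j-rm(1-1/k).
\end{equation}

Let $\fa\subseteq R_t$ be the ideal of $Z_t$. We construct a morphism $(R_t/\fa)[t-j]\to G$ that sends $1$ to a nonzero class $\alpha\in H^{j-t}(G)$.

\smallskip
\emph{Case $t<e$.} Here $\nu_{t+1}(V)\geq\mu_{t+1}=km$. By (a), the ideal of $Z_t$ vanishes to order at least $km$ at every point of $\pi(S)$ near $y$. By Proposition \ref{order}, $(F_lM^\bullet/F_{l-km}M^\bullet)_y$ is a complex of $R_t/\fa$-modules. By (b) it is quasi-isomorphic to $G$. Any cocycle representing a nonzero class in degree $j-t$ gives the morphism.

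\smallskip
\emph{Case $t=e$.} Here $\fa=(g)$ is principal. The module $H^{j-t}(G)$ is supported on $V(g)$, so it contains a nonzero $\alpha$ killed by $g$. The corresponding morphism $R_t[t-j]\to G$ extends to the cone of multiplication by $g$.

\smallskip
Next we check that $u^m(\alpha)\neq0$, where $\alpha$ is viewed in $H^{j-t}(\rho_Y(W_S)_y)$. By Proposition \ref{inj} and naturality, the kernel of $u^m$ on $\cH^{j-n}W_S$ is contained in the kernel of $\cH^{j-n}W_S\to\cH^{j-n}W$. The exact functor $\pi_*$ preserves this inclusion. By Lemma \ref{levels}(3), the direct image of the second kernel meets $F_l$ trivially, so it does not contain $\alpha$.

Finally, Lemma \ref{proj}(3) gives a module $B$ that surjects onto $R_t/\fa$ and has a filtration of length $N\leq\mu_1\cdots\mu_t=m/k$ whose quotients are $\cO_{Z,V}$-modules. The ring $\cO_{Z,V}$ satisfies $(S_r)$ because $x\in V$. Applying Proposition \ref{serre} to $B[t-j]\to G\to\rho_Y(W_S)_y$, we get
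\[
\delta(G)+rm(1-1/k)+r\ \leq\ \dim R_t-(j-t)\ =\ \codim V-j.
\]
This contradicts \eqref{deltaG} and proves Claim \ref{claim}.

\smallskip
\noindent\textbf{Step 4: The estimate.}
By the claim, $\Phi\leq e\,m_e+1\leq c\,m_e$ on all occurring triples. Let $q=\cd(R,I)$. By Lemma \ref{levels}(2), some triple $(V',q,\dim Z)$ occurs. Hence
\[
q\ \leq\ \sigma n+\frac{cn}{k}+c\,m_e\Big(1+\sum_{s=1}^e\mu_s\Big)\ \leq\ \sigma n+\frac{cn}{k}+2c\,m_e\mu_e.
\]
We have $m_e\mu_e\leq k^{2^{c+1}-1}\leq n/k$ and $\sigma\leq\frac{e}{e+r}+\frac1k$. Since $k\geq n^{\epsilon(c)}/2$, we conclude that
\[
q\ \leq\ \frac{e}{e+r}\,n+\frac{(3c+1)n}{k}\ \leq\ \frac{c-1}{c+r-1}\,n+8c\,n^{1-\epsilon(c)}. \qedhere
\]
\end{proof}

\subsection{Sharpness}
The lower bound comes from skeleta of a union of transversal coordinate subspaces. For $r=2$, examples of this kind are due to Dao and Vu \cite{DV}.

\begin{cor}[$=$ Corollary \ref{B}]\label{sharp}
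For all $c,r\geq 1$ we have
\[
1-\frac{1}{\lceil c/r\rceil}\ \leq\ \liminf_{n\to\infty}\frac{h(n,c,r)}{n}\ \leq\ \limsup_{n\to\infty}\frac{h(n,c,r)}{n}\ \leq\ \frac{c-1}{c+r-1}.
\]
In particular, if $r$ divides $c-1$, then $h(n,c,r)/n$ converges to $\frac{c-1}{c+r-1}$.
\end{cor}

\begin{proof}
The last inequality is Theorem \ref{main}. Put $k=\lceil c/r\rceil$, so that $r(k-1)\leq c-1$. If $r$ divides $c-1$, then $rk=c+r-1$ and the outer terms agree. For the first inequality we may assume $k\geq2$. Since we can adjoin variables, it suffices to treat $n=mk$ with $m(k-1)\geq c$.

Divide $n$ vertices into $m$ blocks of size $k$. Let $\Delta_0$ be the simplicial complex of all sets disjoint from at least one block, and let $\Delta$ consist of its faces with at most $n-c$ vertices. Then $\Delta$ is pure, and its Stanley--Reisner ideal $I\subseteq\C[x_1,\dots,x_n]$ has height $c$. The link of a face $F$ in $\Delta$ has dimension $n-c-|F|-1$, and below that degree it has the same homology as the link of $F$ in $\Delta_0$.

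If $F$ is not a union of blocks, its link in $\Delta_0$ is a cone. If $F$ is the complement of $s$ blocks, that link is covered by $s$ simplices whose nerve is a sphere of dimension $s-2$. So a link in $\Delta$ has reduced homology below its top degree exactly when $F$ is the complement of $s$ blocks with $s(k-1)\geq c$. Then $s\geq r+1$, and the homology lies in degree $s-2\geq r-1$.

A Stanley--Reisner ring satisfies $(S_r)$ if every link $L$ has no reduced homology in degrees below $\min\{r-1,\dim L\}$; see \cite{MT}. Thus $\C[\Delta]$ satisfies $(S_r)$. Taking $F=\emptyset$ gives $\widetilde H_{m-2}(\Delta)\neq0$, so $\depth\C[\Delta]\leq m-1$ by Hochster's formula. For squarefree monomial ideals the cohomological dimension equals the projective dimension of the quotient \cite{LyuMon}. Localizing at the origin, we get $h(n,c,r)\geq n-m+1$.
\end{proof}

\subsection{Singular cohomology}

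\begin{cor}[$=$ Corollary \ref{Cc}]\label{barth}
Let $Z\subseteq\P^N_{\C}$ be a closed subscheme of pure codimension $c\geq 2$ satisfying $(S_r)$. Then $H^i(\P^N,\Q)\to H^i(Z,\Q)$ is an isomorphism for
\[
i<\frac{r}{c+r-1}\,N-9c\,N^{1-\epsilon(c)}.
\]
\end{cor}

\begin{proof}
Let $\widehat Z\subseteq\A^{N+1}$ be the cone, and let $j$ be the largest integer with $\cH^j_{\widehat Z}(\cO)\neq0$. Let $\lambda$ be the bound of Theorem \ref{main} for $n=N$. Then $\cH^q_{\widehat Z}(\cO)$ is supported at the vertex for $q>\lambda$.

We claim that $j\leq\lambda+c-1$. Otherwise $W=\tau^{\geq j-c+1}R\Gamma_{\widehat Z}(\cO)$ is supported at the vertex, where $\delta(W)=N+1-j$. The complex $T=\tau^{>c}R\Gamma_{\widehat Z}(\cO)$ has $\delta(T)\geq1$ by the Hartshorne--Lichtenbaum theorem. Lemmas \ref{tensor} and \ref{cousin} then give $H^j(W\otimes^LT)=0$, which contradicts Proposition \ref{inj} with $m=1$.

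By \eqref{lc}, the sheaf $\Q_{\widehat Z}$ lies in perverse degrees $\geq N+1-j$. So the link of the vertex has no reduced rational cohomology in degrees $<N-j$. The link is a circle bundle over $Z$, and its Gysin sequence shows that $H^i(\P^N,\Q)\to H^i(Z,\Q)$ is an isomorphism for $i<N-j$. The bound on $j$ gives the stated range.
\end{proof}

\section{Open Questions}\label{open}

We end with the parts of Huneke's question that are not settled here.

\begin{problem}
Determine the asymptotics of $h(n,c,r)$ when $r$ does not divide $c-1$. In particular, is $h(n,2,2)=o(n)$?
\end{problem}

The examples in Corollary \ref{sharp} are reduced but not normal, and Theorem \ref{main} takes no account of regularity in low codimension.

\begin{problem}
How does the optimal coefficient of $n$ change when $R/I$ also satisfies $(R_s)$ with $s\geq1$? Does Theorem \ref{main} hold for all regular local rings containing $\Q$?
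\end{problem}

Finally, maximal minors show that an error term independent of $r$ must be at least of order $\sqrt n$.

\begin{problem}
For fixed $c$, can the error term in Theorem \ref{main} be replaced by $O(\sqrt n)$ uniformly in $r$? For fixed $c$ and $r$, can it be replaced by a constant?
\end{problem}

\begin{thebibliography}{Lyu93b}

\bibitem[BS90]{BS} W.~Bruns and R.~Schw\"anzl, \emph{The number of equations defining a determinantal variety}, Bull. London Math. Soc. \textbf{22} (1990), 439--445.

\bibitem[Bur26]{Bur} A.~Burke, \emph{Local cohomological defect and a conjecture of Musta\c{t}\u{a}--Popa}, arXiv:2602.05197.

\bibitem[CDO26]{CDO} Q.~Chen, B.~Dirks and S.~Olano, \emph{Filtrations on local cohomology and injectivity theorems}, arXiv:2609.16196.

\bibitem[DT16]{DT} H.~Dao and S.~Takagi, \emph{On the relationship between depth and cohomological dimension}, Compos. Math. \textbf{152} (2016), 876--888.

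\bibitem[DV24]{DV} H.~Dao and T.~Vu, preprint on the regularity of squarefree monomial ideals with linear presentation, 2024.

\bibitem[Fal80]{Fal} G.~Faltings, \emph{\"Uber lokale Kohomologiegruppen hoher Ordnung}, J. Reine Angew. Math. \textbf{313} (1980), 43--51.

\bibitem[HTT08]{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Progr. Math. 236, Birkh\"auser, 2008.

\bibitem[Hun92]{Hun} C.~Huneke, \emph{Problems on local cohomology}, Free resolutions in commutative algebra and algebraic geometry (Sundance, 1990), Jones and Bartlett, 1992, 93--108.

\bibitem[HL90]{HL} C.~Huneke and G.~Lyubeznik, \emph{On the vanishing of local cohomology modules}, Invent. Math. \textbf{102} (1990), 73--93.

\bibitem[Lyu84]{LyuMon} G.~Lyubeznik, \emph{On the local cohomology modules $H^i_{\mathfrak a}(R)$ for ideals $\mathfrak a$ generated by monomials in an $R$-sequence}, Complete intersections, Lecture Notes in Math. 1092, Springer, 1984, 214--220.

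\bibitem[Lyu93a]{LyuEt} G.~Lyubeznik, \emph{\'Etale cohomological dimension and the topology of algebraic varieties}, Ann. of Math. \textbf{137} (1993), 71--128.

\bibitem[Lyu93b]{LyuD} G.~Lyubeznik, \emph{Finiteness properties of local cohomology modules (an application of $D$-modules to commutative algebra)}, Invent. Math. \textbf{113} (1993), 41--55.

\bibitem[MT09]{MT} S.~Murai and N.~Terai, \emph{$h$-vectors of simplicial complexes with Serre's conditions}, Math. Res. Lett. \textbf{16} (2009), 1015--1028.

\bibitem[MP22]{MP} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge filtration on local cohomology, Du Bois complex and local cohomological dimension}, Forum Math. Pi \textbf{10} (2022), e22.

\bibitem[Ogu73]{Ogus} A.~Ogus, \emph{Local cohomological dimension of algebraic varieties}, Ann. of Math. \textbf{98} (1973), 327--365.

\bibitem[PS73]{PS} C.~Peskine and L.~Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973), 47--119.

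\bibitem[Sai88]{Sai88} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 849--995.

\bibitem[Sai90]{Sai90} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem[Sai00]{Sai00} M.~Saito, \emph{Mixed Hodge complexes on algebraic varieties}, Math. Ann. \textbf{316} (2000), 283--331.

\bibitem[Var13]{Var} M.~Varbaro, \emph{Cohomological and projective dimensions}, Compos. Math. \textbf{149} (2013), 1203--1210.

\bibitem[WZ21]{WZ} U.~Walther and W.~Zhang, \emph{Local cohomology---an invitation}, arXiv:2106.09796.

\end{thebibliography}

\end{document}
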